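# Poles of the $G_2\times GL_n$ L-functions and functorial lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gurevich and Segal proved that the standard L-function of a cuspidal representation $\pi$ of $G_2$ has a pole at $s=2$ exactly when the Rallis–Schiffmann lift of $\pi$ is non-zero. We determine all poles of $L^S(s,\pi\times\tau)$ in $\operatorname{Re}s>1$, for every cuspidal $\tau$ on every $GL_n$, and the representations $\pi$ that have them. We also characterize the poles of character twists at $s=1$ by weak lifts from $PGL_3$ and $PU_3$, a problem posed by Segal. No genericity or local hypothesis is imposed. The same argument gives the weak adjoint lift to $GL_8$ of every cuspidal representation of $GL_3$.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$. Let $G$ be the split group $G_2$, and let $\mathrm{st}$ be the 7-dimensional representation of $\hat G$. Write $c(\pi)=(c_v(\pi))$ for the Satake family of $\pi$. Equalities of Satake families, and *weak lifts*, refer to almost all places.

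We write $L^S(s,\pi\times\tau)$ for the partial L-function of $\mathrm{st}\otimes\mathrm{std}$. The finite set $S$ is sufficiently large in terms of $\pi$ and contains the ramified places of $\tau$.

### Previous results

* Gurevich and Segal [GS] proved that $L^S(s,\pi)$ has a pole at $s=2$ if and only if the Rallis–Schiffmann lift of $\pi$ is non-zero. They showed that the order is at most two and characterized the double poles.
* Segal [Se1] located the possible poles of character twists and treated the twisted poles at $s=2$. In [Se2, §1] he states as an open problem the classification, in terms of functorial lifts, of the $\pi$ for which a character twist has a pole at $s=1$.
* The untwisted pole at $s=1$ is understood for globally generic $\pi$ [GJ]. Bakić, Horawa, Li-Huerta and Sweeting [BHLS] relate the twisted pole to theta lifts to $PU_3$ in their study of dihedral long root packets.
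* Du, Peng and Wang [DPW] obtain a coarse classification: every discrete Satake family on $G_2$ comes from an Arthur parameter of $PGSO_8$. They leave open which parameters occur. Takanashi [T] proves multiplicity formulas for generic families that are given as lifts from $PGL_3$ or $SO_4$.
* Gan [G] proved the weak adjoint lift for cuspidal representations of $GL_3$ that have a discrete series component at a finite place.

### New results

A *parameter* of degree $N$ is a formal sum $\psi=\sum\mu_i[d_i]$, where $\mu_i$ is unitary cuspidal on $GL_{n_i}$ and $\sum n_id_i=N$. Its Satake family is
$$c_v(\psi)=\bigoplus_i c_v(\mu_i)\otimes\operatorname{diag}\big(q_v^{(d_i-1)/2},\dots,q_v^{(1-d_i)/2}\big).$$
It is *generic* if every $d_i=1$. We write $[d]$ for $1[d]$ and $\omega_\psi$ for the central character.

For an étale cubic algebra $E$, let $\rho_E$ be the generic parameter of degree 2 with $L(s,\rho_E)=\zeta_E(s)/\zeta_F(s)$.

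**Theorem A.** Let $\pi$ be a cuspidal representation of $G(\mathbb A)$. All $L^S(s,\pi\times\tau)$ are meromorphic, and the following are equivalent.

1. For some $n$ and some unitary cuspidal $\tau$ on $GL_n$, $L^S(s,\pi\times\tau)$ has a pole in $\operatorname{Re}s>1$.
2. $\pi$ is nearly equivalent to a constituent of a representation induced from a non-unitary cuspidal representation of a proper Levi subgroup.
3. For infinitely many $v$, $\mathrm{st}(c_v(\pi))$ has an eigenvalue of absolute value at least $q_v^{1/2}$.
4. $\mathrm{st}(c(\pi))=c(\phi)$ for a parameter $\phi$ in the table below, where $E$ is an étale cubic algebra and $\mu$ is cuspidal on $PGL_2$.

If $\omega_\tau$ is normalized to be trivial on the diagonal $\mathbb R_{>0}$, the table lists all poles in $\operatorname{Re}s>1$.

| | $\phi$ | Poles of $L^S(s,\pi\times\tau)$ |
|---|---|---|
| (a) | $\rho_E[3]+\omega_{\rho_E}$ | $s=2$, of order the multiplicity of $\tau$ in $\rho_E$ |
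| (b) | $\mu[2]+[3]$ | $s=2$, simple, if $\tau=1$; $s=3/2$, simple, if $\tau=\mu$ and $L(1/2,\mu)\ne0$ |
| (c) | $\mu[2]+\operatorname{Ad}\mu$ | $s=3/2$, simple, if $\tau=\mu$ |

The theorem of [GS] concerns the case $\tau=1$, $s=2$.

For an étale quadratic algebra $K$ with character $\chi_K$, let $PU_K$ be the quasi-split adjoint unitary group in three variables. It is $PGL_3$ when $K$ is split. Its L-group maps to $SL_3(\mathbb C)\rtimes\mathbb Z/2\subset\hat G$, and $\mathrm{st}$ pulls back to $\chi_K\oplus\operatorname{Ind}_K^F\mathrm{std}$.

**Theorem B.** Let $\pi$ be cuspidal and let $\chi$ be a unitary Hecke character. In (1) and (2), assume that $\pi$ does not satisfy the conditions of Theorem A.

1. $L^S(s,\pi\times\chi)$ has a pole at $s=1$ if and only if $\chi=\chi_K$ for some $K$ and $\pi$ is a weak lift of an automorphic representation of $PU_K$. If $\chi=1$, that representation can be taken cuspidal.
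2. $\pi$ has a weak lift to $GL_7$ if and only if $L^S(s,\pi)$ has no zero at $s=1$. In that case, some $L^S(s,\pi\times\tau)$ with $\tau$ unitary cuspidal and $n\le6$ has a pole at $s=1$ if and only if $\pi$ is a weak lift from split $SO_4$ or from some $PU_K$.
3. Suppose that $\pi$ satisfies the conditions of Theorem A and that $S$ is also large in terms of $\chi$. Then $L^S(s,\pi\times\chi)$ has a pole at $s=1$ if and only if $\pi$ is of type (c), $\chi=\chi_K\neq1$, $\mu\otimes\chi\cong\mu$ and $L(1/2,\mu)\ne0$. Such a $\pi$ is again a weak lift from $PU_K$.

**Theorem C.** For every cuspidal representation $\sigma$ of $GL_3(\mathbb A)$ there is an isobaric automorphic representation of $GL_8(\mathbb A)$ with Satake family $\operatorname{Ad}c(\sigma)$.

### Method and scope

We use the trace formula of $PGSO_8$ twisted by triality, as in [G, DPW, T], and the approach to weak transfer of Arthur and Shin [Shin]. Both $G_2$ and $SL_3$ are twisted endoscopic groups, and their Satake classes have the same image in $Spin_8$. So Hecke operators alone do not separate their contributions. The key step, Lemma 2, shows that the two contributions cannot cancel.

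We do not claim the bare transfer from $G_2$ to $GL_8$ as new, in view of [DPW]. We prove it here in the finer form that we need.

The stabilized trace formula and Arthur's classification rest on the twisted weighted fundamental lemma, proved in Halleck-Dubé's recent preprint [HD]. The classification also uses [AGIKMS]. We use these results as cited. Theorem B gives weak lifts rather than the non-vanishing of a particular theta integral. We do not prove that $L^S(1,\pi)\neq0$ in general.

## 2. Results used

**(F1) General linear groups** [JS, MW1, Sha]. An isobaric representation, and in particular a parameter, is determined by its Satake family. The discrete representations of $GL_N$ have the parameters $\mu[d]$. For $\mu$ unitary cuspidal, every eigenvalue $a$ of $c_v(\mu)$ has *exponent* $\log_{q_v}|a|$ in $(-\frac12,\frac12)$.

The function $L^S(s,\mu\times\mu')$ is meromorphic and has no zero in $\operatorname{Re}s\ge1$. Its poles in $\operatorname{Re}s\geq0$ are simple, and occur at the points $1+it$ with $\mu'^\vee=\mu|\det|^{it}$. For generic $A,B$, let $\langle A,B\rangle$ be the order of the pole of $L^S(s,A\times B^\vee)$ at $s=1$. It counts the pairs of equal terms.

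The partial symmetric square, exterior square and Asai L-functions have no zero at $s=1$. A self-dual $\mu$ is *orthogonal* or *symplectic* according as the first or the second has a pole there. We call $\mu[d]$ orthogonal if $\mu$ is orthogonal and $d$ is odd, or $\mu$ is symplectic and $d$ is even.

**(F2) Classical groups** [A, R, M]. The standard Satake family of a discrete representation of $SL_2$, or of split $SO_{2m}$ with $m\geq2$, is that of a sum of distinct orthogonal terms. Every generic such sum of degree $2m$ with trivial central character occurs for $SO_{2m}$.

Automorphic representations of the quasi-split $U_3$ have a weak base change to $GL_3(\mathbb A_K)$. A generic parameter of degree 3 over $K$ is such a base change if its terms $\mu$ are distinct and each $L^S(s,\mu,\mathrm{As}^+)$ has a pole at $1$.

We also use cyclic base change and automorphic induction $\mathrm{AI}$ [AC]. A generic sum of distinct orthogonal terms of total degree 2 has the form $\mathrm{AI}_K(\nu)$, with $K$ a field and $\nu|_{\mathbb A^\times}=1$. Its central character is $\chi_K\neq1$.

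**(F3) Known poles for $G_2$.** Let $\pi$ be cuspidal and $\chi$ of finite order. By [Se1] (see also [Se2, §1]), $L^S(s,\pi\times\chi)$ is holomorphic at every real $s>1$ other than $2$. At $s=1$ it has at most a simple pole, and only if $\chi^2=1$.

If $L^S(s,\pi)$ has a pole at $2$, then by [GS, GG] the family $\mathrm{st}(c(\pi))$ is that of $\mu[2]+[3]$ with $\mu$ cuspidal, or of $(1+\chi_K)[3]+\chi_K$.

**(F4) The stable trace formula** [MW2, X.8.1; HD]. Let $X$ be one of the groups or twisted spaces of §3. Fix a large finite set of places $V$, an infinitesimal character $\lambda$, and a Satake family $c=(c_v)_{v\notin V}$. The $(\lambda,c)$-part of the discrete part of the trace formula is a distribution on $X(F_V)$, and
$$I^X_{\lambda,c}(f)=\sum_{X'}i(X,X')\,S^{X'}_{\lambda,c}(f^{X'}).\tag{1}$$
The sum is over the elliptic endoscopic data unramified outside $V$. The coefficients are positive, and $i(X,X)=1$ when $X$ is a group. The distribution $S^{X'}_{\lambda,c}$ is stable and collects all data on $X'$ that map to $(\lambda,c)$. By archimedean spectral transfer [MW2, IV.3], (1) holds for all smooth compactly supported $f$.

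The distribution $I^X$ is the sum of the trace on $L^2_{\rm disc}$ and of terms attached to discrete representations of proper Levi subgroups $M$. Each such representation is fixed by a (twisted) Weyl element $w$ with $w-1$ invertible on $\mathfrak a_M$. Then $w-1$ is an isogeny of $A_M$, so the central character has *finite order* on $A_M(\mathbb A)$.

Finally, a semisimple class of $\hat G$ is determined by its image under $\mathrm{st}$. The eigenvalues of $1\oplus\mathrm{st}$ have the form
$$\{1,1,x^{\pm1},y^{\pm1},z^{\pm1}\},\qquad xyz=1.\tag{2}$$

## 3. The contributions of $G_2$ and $SL_3$ do not cancel

### Endoscopic data

Let $H$ be split $PGSO_8$, with pinned torus $T$, Weyl group $W$, and a pinned automorphism $\theta$ of order three. Put $\tilde H=H\theta$ and $J=SL_3$. We also write $\theta$ for the dual automorphism of $\hat H=Spin_8(\mathbb C)$.

Then $\hat G=\hat H^\theta$, with maximal torus $\hat T^\theta$ and Weyl group $W^\theta$. The three 8-dimensional representations $r_1,r_2,r_3$ of $\hat H$ all restrict to $1\oplus\mathrm{st}$.

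The elliptic endoscopic groups are as follows; see [G, T] for the first two rows.

| $X$ | Elliptic endoscopic groups |
|---|---|
| $\tilde H$ | $G$, $SO_4$, $J$ |
| $G$ | $G$, $SO_4$, $PGL_3$ |
| $SO_4$ | $SO_4$, and the tori $K^1\times K^1$ for quadratic fields $K$ |
| $J$ | $J$, and the norm one tori of cyclic cubic fields |
| $PGL_3$ | $PGL_3$ |

In the first two rows the groups are split and the L-embeddings are the obvious ones. In both rows the dual of $SO_4$ is the centralizer of an involution in $\hat G$.

The group $\hat J=PGL_3(\mathbb C)$ is the centralizer of $\varepsilon\theta$. Here $\varepsilon\in\hat T^\theta$ is the element on which the short simple root of $\hat G$ is $1$ and the long one is $e^{2\pi i/3}$. The roots of $\hat T^\theta$ in $\hat J$ are the short roots of $\hat G$. Thus each $r_i$ restricts to the adjoint representation of $\hat J$.

Let $M_0\subset H$ be the Levi subgroup given by the three outer nodes. For $\{i,j,k\}=\{1,2,3\}$ we have
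$$\hat M_0=\{(g_1,g_2,g_3)\in GL_2^3:\det g_1=\det g_2=\det g_3\},\qquad r_i=g_i\oplus g_i^\vee\oplus(g_j\otimes g_k^\vee).\tag{3}$$
Since $\varepsilon$ is central in $\hat M_0$, the group $\hat L=\hat M_0^\theta\cong GL_2$ is a Levi subgroup of both $\hat G$ and $\hat J$. So $L\cong GL_2$ is a common Levi subgroup of $G$ and $J$. Every proper Levi subgroup of $J$, $SO_4$ or $PGL_3$ is therefore identified with one of $G$, compatibly with the maps of dual groups to $\hat H$.

Choose a strongly regular $\delta_0\in T(F)\theta$. Let $\gamma_0$ be its norm in the common split torus $T_\theta$ of $G$, $J$ and $L$. At every place, normalize the transfer factors for both $G$ and $J$ by
$$\Delta_v(\gamma_0,\delta_0)=1.\tag{4}$$
The canonical adelic factor equals $1$ on rational pairs [KS, §7.3]. Hence this normalization is valid in (1) once $V$ is large. As in [MW2], test functions include a Haar measure, and a transfer is determined up to its stable orbital integrals.

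### Local transfer

**Lemma 1.** Let $k=F_v$, and let $f$ run over the test functions on $\tilde H(k)$.

1. For every representation $\rho$ of $L(k)$ of finite length,
$$\operatorname{tr}(\operatorname{Ind}_L^J\rho)(f^J)=\operatorname{tr}(\operatorname{Ind}_L^G\rho)(f^G).$$
2. Let $v$ be finite. Every test function on $G(k)$ is a transfer $f^G$. For every cuspidal function $h$ on $J(k)$ there is an $f$ with $f^J=h$ and $f^G=0$.
3. Let $v$ be archimedean. A stable virtual character of $G(k)$ that vanishes on all $f^G$ is zero.

*Proof.* (1) Transfer commutes with constant terms [MW2, I.3]. For $X'=G$ or $J$ this says
$$(f^{X'})_L=(f_{M_0\theta})^L,$$
where the transfer factor on the right is the restriction of the factor for $X'$.

The two endoscopic data of $M_0\theta$ that arise have the same L-embedding. Their semisimple elements differ by the central element $\varepsilon$. Their relative transfer factors therefore agree, so the two restricted factors are proportional. By (4) they are equal. Characters of $L(k)=GL_2(k)$ are stable, so the assertion follows.

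(2) Let $\tilde M$ be a standard twisted Levi subspace, possibly $\tilde H$. By [MW2, I.4.11–4.12], transfer is an isomorphism
$$I_{\rm cusp}(\tilde M)\ \cong\ \bigoplus_{M'}SI_{\rm cusp}(M')^{\operatorname{Aut}(M')}.\tag{5}$$
Here $I$ and $SI$ are the spaces of orbital and stable orbital integrals, and $M'$ runs over the elliptic endoscopic data.

An automorphism of the datum $J$ lies in $Z(\hat H)\hat J$, because $1-\theta$ is bijective on $Z(\hat H)$. An automorphism of the datum with $\hat M'=\hat M^\theta$ lies in $Z(\hat M)\hat M^\theta$, because $(\hat M_{\rm ad})^\theta$ is connected. All these groups are split, so these automorphisms act trivially on functions. Taking $\tilde M=\tilde H$ in (5) gives the second assertion.

The rule $\hat M'=\hat M^\theta$ is a bijection from the standard twisted Levi subspaces of $\tilde H$ to the standard Levi subgroups of $G$. It identifies their relative Weyl groups.

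Filter $I(\tilde H)$ and $SI(G)$ by the vanishing of constant terms [MW2, I.4.2]. The graded pieces of the first space are $I_{\rm cusp}(\tilde M)^{W(\tilde M)}$. Those of the second lie in $SI_{\rm cusp}(M')^{W(M')}$. By (5) and averaging over these finite groups, transfer is surjective on every graded piece. Hence it is surjective.

(3) Let $\Theta\ne0$ be a stable virtual character. Choose a strongly $\tilde H$-regular $\gamma\in G(k)$ with $\Theta(\gamma)\neq0$. By [KS, Lemma 3.3.B], its centralizer is admissibly identified with $(T_1)_\theta$ for a $\theta$-stable maximal $k$-torus $T_1\subset H$.

The map $T_1(k)\to(T_1)_\theta(k)$ has open image, so its cokernel is a 2-group. The cokernel is also killed by 3. Indeed, $t\mapsto t\theta(t)\theta^2(t)$ defines a map $(T_1)_\theta\to T_1$ whose composite with the projection is cubing. Thus $\gamma$ is a norm of some $\delta\in\tilde H(k)$.

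Since the Weyl group of $G$ is $W^\theta$, each strongly regular element of $\tilde H(k)$ has at most one stable class of norms in $G$. Take $f\ge0$ supported close to $\delta$, with $f(\delta)>0$. The stable orbital integrals of $f^G$ are then supported near the class of $\gamma$, are non-zero at $\gamma$, and have almost constant argument. The Weyl integration formula gives $\Theta(f^G)\neq0$. ∎

### Positivity

Let $V$ be any finite set of places. Call a sum $\sum m(\sigma)\operatorname{tr}\sigma$ of irreducible characters of $X(F_V)$ *positive* if:

* all $m(\sigma)\ge0$;
* only finitely many archimedean components occur;
* for each compact open subgroup at the finite places, only finitely many terms have fixed vectors.

By linear independence of characters, the coefficients of such a sum are determined by the distribution.

**Lemma 2.** Let $R$ and $R'$ be stable positive sums on $G(F_V)$ and $J(F_V)$ respectively. Suppose that every term of $R'$ occurs in the restriction of an irreducible generic representation of $GL_3(F_V)$. If
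$$R(f^G)+R'(f^J)=0$$
for all $f$, then $R=R'=0$.

*Proof.* A stable distribution on $J(F_V)$ is invariant under conjugation by $GL_3(F_V)$. The restriction to $J(F_V)$ of an irreducible generic representation is multiplicity free, and its constituents form one $GL_3(F_V)$-orbit. So we can write
$$R'=\sum m(\sigma)\operatorname{tr}(\sigma|_J),\qquad m(\sigma)>0,$$
with $\sigma$ irreducible generic on $GL_3(F_V)$.

We induct on $|V|$. The case $V=\emptyset$ is trivial.

Suppose that some $\sigma$ in this sum has an essentially square-integrable component $\sigma_v$. Then $v$ is finite. Let $h$ be a pseudo-coefficient of one constituent of $\sigma_v|_J$. For irreducible generic $\sigma'_v$, the trace of $h$ on $\sigma'_v|_J$ is $1$ if $\sigma'_v|_J\cong\sigma_v|_J$, and is $0$ otherwise.

By Lemma 1(2), choose $f_v$ with $f_v^J=h$ and $f_v^G=0$. Inserting $f_v$ gives a relation of the same kind over $V\setminus\{v\}$ whose second sum is non-zero. This contradicts the induction hypothesis.

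Hence every component of every $\sigma$ is fully induced from $GL_2\times GL_1$. So $\sigma|_J=\operatorname{Ind}_L^J\rho_\sigma$ for a representation $\rho_\sigma$ of $L(F_V)$. Put
$$R''=\sum m(\sigma)\operatorname{tr}\operatorname{Ind}_L^G\rho_\sigma .$$
This sum is stable. It is also positive, since a bound on the level of $\operatorname{Ind}_L^G\rho_\sigma$ bounds the level of $\rho_\sigma$, and hence that of $\sigma|_J$.

By Lemma 1(1), $(R+R'')(f^G)=0$ for all $f$. Applying Lemma 1(2) and (3) one place at a time gives $R+R''=0$. All coefficients are non-negative, so $R=R''=0$. Therefore $R'=0$. ∎

### The global consequence

Call a family of semisimple classes in $\hat H$ *accessible* if it is the image of the Satake family of one of the following.

* **(S1)** A discrete representation of a Levi subgroup $M\subseteq H$ whose central character has finite order on $A_M(\mathbb A)$.
* **(S2)** A representation of the same kind on a proper Levi subgroup of $G$.
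* **(S3)** An automorphic character of an elliptic endoscopic torus of $SO_4$ or $J$.
* **(S4)** A discrete representation of $PGL_3$ or $SO_4$, or the trivial representation of $J$.

**Proposition 3.** The image $c$ of the Satake family of any cuspidal representation of $G$ or $J$ is accessible.

*Proof.* Suppose not. Take $V$ large, and let $\lambda$ be the image of the infinitesimal character of the given representation.

By (F4), $I^{\tilde H}_{\lambda,c}=0$. No proper Levi subgroup or endoscopic torus of $G$, $J$, $SO_4$ or $PGL_3$ contributes at $c$. Formula (1) for $SO_4$ and $PGL_3$ then gives
$$S^{SO_4}_{\lambda,c}=S^{PGL_3}_{\lambda,c}=0.$$

Formula (1) for $G$ and $J$ now shows that $S^G_{\lambda,c}$ and $S^J_{\lambda,c}$ are the traces on the $(\lambda,c)$-parts of the discrete spectra. They are therefore stable positive sums, and at least one is non-zero.

The residual spectrum of $SL_3$ consists of the constants, which do not contribute at $c$. So the terms of $S^J_{\lambda,c}$ are cuspidal. They occur in restrictions of cuspidal, hence generic, representations of $GL_3$.

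Formula (1) for $\tilde H$ reads
$$0=i(\tilde H,G)\,S^G_{\lambda,c}(f^G)+i(\tilde H,J)\,S^J_{\lambda,c}(f^J).$$
This contradicts Lemma 2. ∎

## 4. The parameter of an accessible family

**Proposition 4.** Let $c$ be an accessible family whose classes meet $\hat T^\theta$. There is a parameter $\psi$ of degree 8 with $c(\psi)=r_i(c)$ for $i=1,2,3$. It has the following properties.

* **(P1)** $\psi=\psi_0+\psi_1+\psi_1^\vee$, where every term of $\psi_0$ is orthogonal.
* **(P2)** If $\xi[d]$ is a term of $\psi$ and $\xi$ is a character, then $\xi$ has finite order.
* **(P3)** If $\psi$ is generic, at least one of the following holds:
  * **(I)** $\psi$ is a sum of distinct orthogonal terms;
  * **(II)** $\psi=1+1+\sigma+\sigma^\vee$, with $\deg\sigma=3$ and $\omega_\sigma=1$;
  * **(III)** $\psi=1+\tau+\tau^\vee+\operatorname{Ad}\tau$, with $\deg\tau=2$;
  * **(IV)** $\psi$ contains $\xi+\xi^{-1}$ for a character $\xi\neq1$.

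*Proof.* The three families $r_i(c)$ coincide, so $\psi$ will be independent of $i$.

We repeatedly pull automorphic forms back along central isogenies. A suitable right translate has non-zero pull-back. Its Satake family is the image under the dual isogeny. Square-integrability modulo the centre is preserved, by Langlands' criterion on exponents.

**Source (S1).** Let $p_i:SO_8\to H$ be dual to $r_i$. The group $p_i^{-1}(M)$ is a product of general linear groups and a split $SO_{2m}$ with $m\ne1$. So (F1) and (F2) give $\psi$ with (P1) and (P2). If $M=H$, then (I) holds.

Suppose that $M$ is proper and $\psi$ is generic. Up to conjugacy, $M$ lies in a Levi subgroup of type $A_3$ or equals $M_0$.

The inverse image of a Levi subgroup of type $A_3$ is $GL_4$ for two values of $i$, and is $GL_1\times SO_6$ for the third. Its dual group is
$$\{(g,t)\in GL_4\times GL_1:\det g=t^2\}.$$
Two of the $r_i$ restrict to $g\oplus g^\vee$ and $t\oplus t^{-1}\oplus(t^{-1}\wedge^2g)$. Hence $\psi=\eta+\eta^\vee$ and $\psi\supset\xi+\xi^{-1}$, where $\deg\eta=4$ and $\omega_\eta=\xi^2$. If $\xi\neq1$, we have (IV). If $\xi=1$, then $\eta$ contains $1$, and we have (II).

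If $M=M_0$, formula (3) gives cuspidal $\tau_1,\tau_2,\tau_3$ on $GL_2$ such that, on Satake families,
$$\psi=\tau_i+\tau_i^\vee+\tau_j\otimes\tau_k^\vee\qquad(\{i,j,k\}=\{1,2,3\}).$$
Since $\deg\psi<12$, two of the sums $\tau_i+\tau_i^\vee$ share a term. Say $\tau_2\in\{\tau_1,\tau_1^\vee\}$.

Then $\tau_1\otimes\tau_2^\vee$ is a twist of $1+\operatorname{Ad}\tau_1$, so it has at most one term of degree 2. As $\psi\supset\tau_1+\tau_1^\vee$, the formula with $i=3$ forces $\tau_3\in\{\tau_1,\tau_1^\vee\}$. So two of the three $\tau_i$ are equal, and the formula gives (III).

**Source (S2).** Embed the Levi subgroup in a maximal one, which is $GL_2$. We get a parameter $\tau$ of degree 2 whose terms have central characters of finite order.

For one maximal Levi subgroup, $\psi$ is given by the formula in (III). For the other, it is given by the formula in (II) with $\sigma=\tau+\omega_\tau^{-1}$. Properties (P1) and (P2) hold because $\operatorname{Ad}\tau$ is a sum of orthogonal terms if $\tau$ is discrete, and equals $1+\xi_1/\xi_2+\xi_2/\xi_1$ if $\tau=\xi_1+\xi_2$.

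**Source (S3).** By the Langlands correspondence for tori, the family comes from a homomorphism of the Weil group.

For $J$, the image lies in $\hat T^\theta\rtimes\mathbb Z/3\subset\hat J$. This gives
$$\psi=\xi+\xi^{-1}+\mathrm{AI}_E(\nu)+\mathrm{AI}_E(\nu^{-1}),$$
where $\xi$ is a cubic character of the cyclic field $E$ and the three conjugates of $\nu$ have product $1$. If $\mathrm{AI}_E(\nu)$ is not cuspidal, then $\nu$ is Galois invariant and $\nu^3=1$. So (P1), (P2) and (IV) hold.

For $SO_4$, the image lies in $\hat T^\theta\rtimes\{\pm1\}\subset\hat G$. This gives
$$\psi=1+\chi_K+\sum_{i=1}^3\mathrm{AI}_K(\nu_i),\qquad\nu_1\nu_2\nu_3=1,\quad\nu_i|_{\mathbb A^\times}=1.\tag{6}$$
All terms are orthogonal. If a term is repeated, then after renumbering either $\nu_3=1$ or $\nu_1=\nu_2$. The first case is (II) with $\sigma=\chi_K+\mathrm{AI}_K(\nu_1)$. The second is (III) with $\tau=\mathrm{AI}_K(\nu_1)$.

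**Source (S4).** For $PGL_3$ we get the formula in (II), with $\sigma$ cuspidal or $\sigma=\xi[3]$ and $\xi^3=1$. The trivial representation of $J$ gives $[5]+[3]$.

For $SO_4$, apply (F2) to the representation and to its pull-back to $SL_2\times SL_2$. This gives parameters $\psi_4,\psi_3,\psi_3'$ of degrees $4,3,3$ with
$$\psi=1+\psi_3+\psi_4,\qquad\wedge^2\psi_4=\psi_3+\psi_3'.$$
Each is a sum of distinct orthogonal terms and has trivial central character. This proves (P1) and (P2). It also shows $1\not\subset\psi_3$, by the last paragraph of (F2).

Suppose that $\psi$ is generic and satisfies neither (I) nor (IV). Then $\psi_4$ and $1+\psi_3$ share a term.

If that term has degree 1 or 3, then $\psi_4=1+\sigma$ for some $\sigma$. Hence $\wedge^2\psi_4=\sigma+\sigma$ and $\psi_3=\sigma$. This is (II).

If it has degree 2, then
$$\psi_3=\chi_K+\mathrm{AI}_K(\nu),\qquad\psi_4=\mathrm{AI}_K(\nu)+\mathrm{AI}_K(\nu'),$$
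with $\nu$ and $\nu'$ trivial on $\mathbb A^\times$. Now
$$\wedge^2\psi_4=\chi_K+\chi_K+\mathrm{AI}_K(\nu\nu')+\mathrm{AI}_K(\nu/\nu').$$
After inverting $\nu'$ if necessary, $\psi_3=\chi_K+\mathrm{AI}_K(\nu\nu')$. So $\psi$ has the form (6), which we have treated. ∎

**Proof of Theorem C.** Restricting cusp forms in $\sigma$ gives a cuspidal representation of $J$. Each $r_i$ restricts to the adjoint representation of $\hat J$. Apply Propositions 3 and 4. ∎

From now on $\pi$ is cuspidal on $G$, and $\psi$ is the parameter given by Propositions 3 and 4. Thus $c(\psi)=1\oplus\mathrm{st}(c(\pi))$, and
$$L^S(s,\pi\times\tau)=L^S(s,\psi\times\tau)/L^S(s,\tau)\tag{7}$$
is meromorphic.

## 5. Proof of Theorem A

**Proposition 5.** If $\psi$ is not generic, then $\psi=1+\phi$ with $\phi$ of type (a), (b) or (c).

*Proof.* Write $\psi=\sum_dA_d[d]$ with each $A_d$ generic. By (P1), $A_d$ is self-dual. For even $d$ it also has even degree and trivial central character.

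Consider the partition of 8 in which $d$ has multiplicity $\deg A_d$. It is one of
$$(7,1),\ (5,3),\ (5,1^3),\ (4^2),\ (3^2,1^2),\ (3,2^2,1),\ (3,1^5),\ (2^4),\ (2^2,1^4).$$

By (2), at almost every place the exponents are $0,0,\pm e_1,\pm e_2,\pm e_3$, with $e_1\geq e_2\geq e_3\geq0$ and $e_1=e_2+e_3$. The bound in (F1) then excludes four partitions:

* for $(4^2)$ and $(2^4)$, no exponent is zero;
* for $(5,1^3)$, we would have $e_1=2$, $e_2=1$ and $e_3<\frac12$;
* for $(3,1^5)$, we would have $e_1=1$ and $e_2,e_3<\frac12$.

**The partitions $(7,1)$, $(5,3)$ and $(3,2^2,1)$.** The only eigenvalues of absolute value one come from the two characters $A_d$ with $d$ odd. By (2), both characters are trivial.

In the first two cases, (7) gives $L^S(s,\pi)$ a pole at $s=4$ or $s=3$. This contradicts (F3).

In the third case $\psi=1+A_2[2]+[3]$. So $L^S(s,\pi)$ has a pole at $2$, and (F3) shows that $A_2$ is cuspidal. This is type (b).

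**The two remaining partitions.** Put $A=A_3$ and $e=1$ for $(3^2,1^2)$. Put $A=A_2$ and $e=\frac12$ for $(2^2,1^4)$. Let $a_1,a_2$ be the eigenvalues of $c_v(A)$, and put $u_i=q_v^ea_i$.

Since $A$ is self-dual, $u_1^{\pm1}$ and $u_2^{\pm1}$ are two of the three pairs in (2). The third pair is therefore $(u_1u_2)^{\pm1}$ or $(u_1/u_2)^{\pm1}$.

The other four eigenvalues of $c_v(\psi)$ belong to a generic parameter, whereas $|u_1u_2|\geq q_v$. So those four eigenvalues are $1,1,a_1/a_2,a_2/a_1$. By (F1),
$$A+A_1=1+\operatorname{Ad}A\ \text{ for }(3^2,1^2),\qquad A_1=1+\operatorname{Ad}A\ \text{ for }(2^2,1^4).$$

Consider $(3^2,1^2)$, and suppose first that $A$ is cuspidal. Then $\operatorname{Ad}A=A+\omega_A$, so $\omega_A\neq1$ and $A$ is orthogonal. Write $A=\mathrm{AI}_K(\nu)$ as in (F2). Since $\operatorname{Ad}A=\chi_K+\mathrm{AI}_K(\nu^2)$, we get $\nu^3=1$. So $A=\rho_E$ for a non-Galois cubic field $E$.

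If instead $A=\xi_1+\xi_2$, then $A\subset1+1+\xi_1/\xi_2+\xi_2/\xi_1$. Together with self-duality, this gives $A=1+\chi_K$, or $A=\xi+\xi^{-1}$ with $\xi$ cubic. Again $A=\rho_E$ for some $E$. In every case $A_1=1+\omega_A$, so we have type (a).

Consider $(2^2,1^4)$. Here $\psi=1+A[2]+\operatorname{Ad}A$. If $A=\xi+\xi^{-1}$, then $\xi$ has finite order by (P2), and $L^S(s,\pi\times\xi^{-1})$ has the factor $\zeta^S(s-\frac12)$. No other factor vanishes at $s=3/2$. This pole contradicts (F3). So $A$ is cuspidal, and we have type (c). ∎

**Proof of Theorem A.** Suppose that $\psi$ is generic. By (7) and (F1), conditions 1, 3 and 4 fail.

If condition 2 held, $c(\psi)$ would be given by one of the two formulas of source (S2). Here $\tau$ would be an isobaric representation of $GL_2$ with a non-unitary cuspidal constituent. This contradicts uniqueness in (F1).

Suppose that $\psi$ is not generic. Proposition 5 gives condition 4, and condition 3 follows at once. For condition 2, use the formulas of source (S2):

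* in type (a), take (III) with $\tau=\rho_E|\det|$;
* in type (b), take (II) with $\sigma=\tau+\omega_\tau^{-1}$ and $\tau=\mu|\det|^{1/2}$;
* in type (c), take (III) with $\tau=\mu|\det|^{1/2}$.

It remains to verify the table, which also gives condition 1. A term $A[d]$ of $\phi$ contributes
$$\prod_{j=0}^{d-1}L^S\big(s-\tfrac{d-1}2+j,\ A\times\tau\big).$$
By (F1), the only poles of these factors in $\operatorname{Re}s>1$ lie at $s=2$ when $d=3$, and at $s=3/2$ when $d=2$. Their order is $\langle A,\tau\rangle$.

At these points every other factor is evaluated at an argument $\ge1$, and so does not vanish, with one exception. In type (b) with $\tau=\mu$ and $s=3/2$, the factor $L^S(s-1,\mu)$ vanishes exactly when $L(1/2,\mu)=0$. This gives the table. ∎

## 6. Proof of Theorem B

In parts (1) and (2), $\psi$ is generic. By (7), the order of the pole of $L^S(s,\pi\times\tau)$ at $s=1$ is
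$$\langle\psi,\tau^\vee\rangle-\langle1,\tau\rangle.\tag{8}$$

By (P2) and (F3), every character in $\psi$ has square $1$. A non-trivial character occurs at most once, and the trivial character at most twice. Hence (IV) is impossible, $\sigma$ is cuspidal in (II), and $\tau$ is cuspidal in (III).

We use two further facts.

**The twisting observation.** If $-1$ occurs in (2), that multiset is $\{1,1,-1,-1,y^{\pm1},-y^{\pm1}\}$, which is stable under negation. So if $-1$ is an eigenvalue of $c_v(\psi)$ at almost all places inert in $K$, then $\psi\otimes\chi_K=\psi$.

**A tensor identity.** As representations of $\hat G$,
$$\wedge^3\mathrm{st}=\operatorname{Sym}^2\mathrm{st}\oplus\mathrm{st}.\tag{9}$$
Chenevier [C] used this identity to study groups whose elements are conjugate into $G_2$.

**Lemma 6.** Suppose that $\psi$ satisfies (I) and contains $\chi_K\ne1$. Then $\pi$ is a weak lift from $PU_K$.

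*Proof.* The twisting observation gives $\psi\otimes\chi_K=\psi$. By [AC],
$$\psi=1+\chi_K+\mathrm{AI}_K(\sigma)$$
for a generic parameter $\sigma$ of degree 3 over $K$. Let $\iota$ be the non-trivial automorphism of $K/F$. We are free to replace any term $\mu$ of $\sigma$ by $\mu^\iota$.

The terms of $\psi$ are distinct and self-dual. So the terms of $\sigma$ are non-trivial, no two are equal or conjugate, and each satisfies
$$\mu^\vee\in\{\mu,\mu^\iota\}.\tag{10}$$
Put $\omega=\omega_\sigma$. Since $\omega_\psi=1$, we have $\omega\omega^\iota=1$.

By (I), the function
$$L^S(s,\mathrm{AI}_K(\sigma),\wedge^2)=L^S(s,\sigma,\wedge^2)\,L^S(s,\sigma,\mathrm{As}^-)$$
has no pole at $1$. Neither factor vanishes there, so neither has a pole.

Put $\Sigma=\sigma+\sigma^\iota$. Over $K$, identity (9) becomes the identity of Satake families
$$\wedge^3\Sigma+\wedge^2\Sigma=\operatorname{Sym}^2\Sigma+2\Sigma+2\cdot1.$$
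Here $\wedge^3\Sigma$ is the sum of $\omega+\omega\sigma^\vee\otimes\sigma^\iota$ and its conjugate. The cross terms $\sigma\otimes\sigma^\iota$ in $\wedge^2\Sigma$ and $\operatorname{Sym}^2\Sigma$ cancel. Comparing orders of poles at $1$ and dividing by two gives
$$\langle\omega,1\rangle+\langle\omega\sigma^\iota,\sigma\rangle=1+N,\tag{11}$$
where $N=\langle\sigma,\sigma^\vee\rangle$ is the number of self-dual terms of $\sigma$.

*Some choice of $\sigma$ has $\omega=1$.* Suppose not. Then no character $\xi$ in $\sigma$ satisfies $\omega\xi^\iota=\xi$, because $\omega\xi^\iota/\xi$ is the central character of another choice. We show that $\langle\omega\sigma^\iota,\sigma\rangle\le N$, which contradicts (11).

* Let $\sigma$ be cuspidal. If $\omega\sigma^\iota=\sigma$, then $\omega^3\omega^\iota=\omega$, so $\omega=1$. The pairing is therefore zero.
* Let $\sigma=\mu+\xi$ with $\mu$ cuspidal of degree 2. The pairing is at most one. If $\omega\mu^\iota=\mu$, taking central characters gives $\xi^\iota=\xi$. Then $\xi$ is self-dual by (10), so $N\geq1$.
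* Let $\sigma=\xi_1+\xi_2+\xi_3$. An equality $\omega\xi_j^\iota=\xi_k$ with $j\neq k$ gives $\xi_i\xi_j\xi_j^\iota=1$, where $i$ is the third index. Since $\xi_i\neq1$, (10) shows that $\xi_j$ is self-dual. Each $j$ allows at most one $k$, so the pairing is at most $N$.

*Descent.* Choose $\sigma$ with $\omega=1$. Now (11) says that the number of $\iota$-invariant terms equals the number of self-dual terms. By (10), invariant terms are self-dual, so these two sets coincide. Applying (10) again, every term satisfies $\mu^\vee=\mu^\iota$.

Thus, for each term, one of the two Asai L-functions has a pole at $1$. It must be $\mathrm{As}^+$, because $L^S(s,\sigma,\mathrm{As}^-)$ has no pole and none of its factors vanishes at $1$.

By (F2), $\sigma$ is the base change of an automorphic representation $\pi'$ of $U_3$. Its central character satisfies $\omega_{\pi'}(z/\iota(z))=\omega(z)=1$, so $\pi'$ is a representation of $PU_K$. The families of $\pi$ and $\pi'$ have the same image under $\mathrm{st}$. Hence they agree in $\hat G$. ∎

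**Proof of (1).** Suppose there is a pole. If $\chi=1$, then $\langle\psi,1\rangle=2$ by (8). This forces (II), so $\pi$ is a weak lift of the cuspidal representation $\sigma$ of $PGL_3$.

If $\chi\neq1$, then $\chi=\chi_K$ occurs in $\psi$, and (I) or (III) holds. Lemma 6 treats (I).

In case (III), $\chi_K\subset\operatorname{Ad}\tau$, so $\tau=\mathrm{AI}_K(\nu)$ for some $\nu$. Then
$$1+\tau+\tau^\vee+\operatorname{Ad}\tau=1+\chi_K+\mathrm{AI}_K\big(\nu+\nu^\iota/\nu+(\nu^\iota)^{-1}\big).\tag{12}$$
The sum in parentheses is the base change of the principal series of $PU_K$ induced from the character $\nu$ of its torus $\operatorname{Res}_{K/F}\mathbb G_m$. So $\pi$ is a weak lift from $PU_K$.

Conversely, let $\pi$ be a weak lift from $PU_K$. Base change and (F1) give $\psi=1+\chi_K+\mathrm{AI}_K(\sigma)$ for an isobaric $\sigma$. For split $K$, read this as $1+1+\sigma+\sigma^\vee$. Now (8) gives the pole.

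**Proof of (2).** By (8), $L^S(s,\pi)$ has no zero at $1$ exactly when $\psi=1+\phi$ for some $\phi$. By (F1), this is equivalent to the existence of a weak lift to $GL_7$.

Assume this holds. A twist with $n\le6$ has a pole at $1$ exactly when $\phi$ is not cuspidal. If $\pi$ is a weak lift from $SO_4$ or $PU_K$, then $\phi$ splits into degrees $3+4$ or $1+6$, so it is not cuspidal.

Conversely, suppose that $\phi$ is not cuspidal. In case (II), $\pi$ is a weak lift from $PGL_3$. In case (III), it is a weak lift from $L$, which is a Levi subgroup of $SO_4$. In case (I), part (1) applies if $\phi$ contains a character.

So assume (I), and that $\phi$ contains no character. Suppose that a term $\mu$ of $\phi$ has $\omega_\mu=\chi_K\ne1$. At almost every inert place, $c_v(\mu)$ is self-dual of determinant $-1$, so it has the eigenvalue $-1$. The twisting observation gives $\psi\otimes\chi_K=\psi$. Hence $\chi_K\subset\phi$, a contradiction.

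All terms therefore have trivial central character. By (F2) none has degree 2. So $\phi=\phi_3+\phi_4$, with cuspidal terms of degrees 3 and 4.

By (F2), $\phi_4$ comes from a discrete representation $\pi'$ of $SO_4$. As in §4, write $\wedge^2\phi_4=\phi_3^++\phi_3^-$. Both summands are generic, since their exponents are less than 1. We have
$$\wedge^3\phi=1+\phi_3\otimes\phi_4+\phi_3\otimes(\phi_3^++\phi_3^-)+\phi_4 .$$
The L-function of $\operatorname{Sym}^2\phi+\phi$ has a double pole at $1$. So (9) gives $\langle\phi_3,\phi_3^++\phi_3^-\rangle=1$.

Conjugation by an element of $O_4(F)$ of determinant $-1$ exchanges $\phi_3^+$ and $\phi_3^-$. Hence $\pi$ is a weak lift of $\pi'$ or of its conjugate.

**Proof of (3).** In types (a) and (b), a factor can have a pole at $s=1$ only if $\chi$ has finite order. The total order of these poles is at most three.

The factor $L^S(s-1,\rho_E\otimes\chi)$, respectively $L^S(s-1,\chi)$, is holomorphic at $s=1$. It gains a zero there whenever we add to $S$ a place at which $\chi$ is trivial and, in type (a), $E$ splits. There are infinitely many such places, so there is no pole for large $S$.

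In type (c),
$$L^S(s,\pi\times\chi)=L^S(s-\tfrac12,\mu\otimes\chi)\,L^S(s+\tfrac12,\mu\otimes\chi)\,L^S(s,\operatorname{Ad}\mu\otimes\chi).$$
The last factor has a pole at $1$ exactly when $\chi=\chi_K\neq1$ and $\mu\otimes\chi\cong\mu$. That pole is simple, and it survives exactly when $L(1/2,\mu)\neq0$. Finally, (12) with $\tau=\mu|\det|^{1/2}$ shows that $\pi$ is a weak lift from $PU_K$. ∎
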